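\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\def\cD{{\mathcal D}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fn{{\mathfrak n}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

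\title{Deligne's conjecture for elliptic curves in solvable towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and
let $\rho$ be induced from a character of finite order of a number field $K$.
We prove Deligne's conjecture for $L(E,\rho,1)$, including Galois
equivariance, when $K$ is obtained from $\Q$ by successive cyclic extensions.
The field need not be Galois, and the signatures of the field and the
character are arbitrary. We also prove it when $K$ is totally imaginary and
is obtained from any totally real field by cyclic and cubic extensions.
Among the twists covered are all metabelian Artin representations and all
monomial ones with image of odd order.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ and $\rho$ an Artin representation
over $\Q$. Deligne's conjecture \cite{Del} predicts that
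$$
 R(E,\rho)=\frac{L(E,\rho,1)}
 {\epsilon(\rho)\,\Omega_+(E)^{\dim\rho^+}|\Omega_-(E)|^{\dim\rho^-}}
$$
satisfies
\begin{equation}\tag{D}
 R(E,\rho)\in\Qb,\qquad R(E,\rho)^\sigma=R(E,\rho^\sigma)
 \quad\text{for all }\sigma\in\Gal(\Qb/\Q).
\end{equation}
Statements of this kind underlie non-commutative Iwasawa theory and the
equivariant forms of the Birch--Swinnerton-Dyer conjecture.

For Dirichlet characters, (D) is due to Shimura \cite{ShiP}. Bouganis and
Dokchitser \cite{BD} proved it for representations of the false Tate curve
tower, which are built from characters of the fields $\Q(\mu_{p^n})$. They
also obtained algebraicity for characters of any imaginary abelian field.
Related period relations were proved by Virdol \cite{Vir} for totally real
base change, up to algebraic factors, and by Tilouine and Urban \cite{TU} for
quadratic fields, in the integral form conjectured by Hida. If $E$ has complex
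multiplication and $\rho$ is induced from a character, $L(E,\rho,s)$ is a
Hecke $L$-function, and Deligne's conjecture is a theorem of Kufner
\cite{Kuf}. We therefore assume throughout that $E$ has no complex
multiplication.

We prove (D) for the representation induced from any character of finite
order of a field $K$ in the following two cases (see Theorem \ref{thmMAIN},
which is somewhat more general).
\begin{itemize}
\item $K$ is obtained by successive cyclic extensions from $\Q$, or from any
field whose Galois closure has odd degree.
\item $K$ is totally imaginary, and is obtained by successive cyclic or cubic
extensions from an arbitrary totally real field.
\end{itemize}
The false Tate curve tower is metabelian, and the first case gives (D) for
{\em every} Artin representation with metabelian, or even
abelian-by-nilpotent, image (Corollary \ref{corGroups}). We also find
(Corollary \ref{corBSD}) that
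$$
 \frac{L(E/K,1)\sqrt{|\Delta_K|}}
 {\Omega_+(E)^{r_1+r_2}|\Omega_-(E)|^{r_2}}\in\Q
$$
for all these fields, which include every solvable Galois field and every CM
field. For solvable totally real Galois fields, the theorem gives Oda's
period relations for the base change of $E$, even when $E$ is not
parametrised by a Shimura curve over that field. We do not prove (D) for
general $\rho$; see Remark \ref{rmLimits}.

By a theorem of Hida, the values $L(E/K,\chi,1)$ are governed by one
automorphic period for each signature of $\chi$. As in \cite{BD}, the task is
to compare these with $\Omega_\pm(E)$. Identities between $L$-functions do so
only when the central values involved are non-zero. The non-vanishing results
that we use give the comparison up to a radical of a rational number. To
remove the radical, we move $E$ in a Hida family to large weights, where
$s=1$ is not central. This shows that the rational number is a perfect power
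in $\Q_p$ for almost all ordinary $p$.

Real places cause a second difficulty, which is present in every weight. If a
real place splits in a cyclic extension of odd degree, base change sees only
the product of the contributions of the places above it. We separate them by
means of an auxiliary non-normal extension, and construct the base change to
that extension by a patching argument (Proposition \ref{propDescent}).

Several of the tools are borrowed. The use of Galois conjugate twists in
non-vanishing arguments goes back to Rohrlich \cite{Roh}, and that of Brauer
induction for periods over totally real fields follows \cite{Vir}. The
families of modular symbols are those of Hida \cite{HidO} and
Greenberg--Stevens \cite{GS}. Patching of complexes is due to
Calegari--Geraghty \cite{CG} (see also \cite{KT}), and Newton and Thorne
\cite{NT} used patching to carry a functorial lift along a component of a
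deformation space.


\section{Notation and background results}

\subsection{Fields and characters}
We regard $\Qb$ as a subfield of $\C$ and of each $\Qb_p$. A {\em character}
of a number field $K$ is a Hecke character of finite order. We identify it
with a Galois character, so that uniformisers correspond to geometric
Frobenius elements $\Phi_v$. We write $\Ind\chi$ for its induction to $\Q$.

A {\em signature} of $K$ is a function from its real places to $\{\pm1\}$.
It defines a signature of every extension of $K$, denoted by the same letter.
Every signature is that of a quadratic character.

We call $K$ a {\em cyclic tower} over $F$ if there is a chain
$F=K_0\subset\dots\subset K_n=K$ whose steps are cyclic of prime degree. We
call $K$ {\em admissible} if there is such a chain with $F$ totally real, in
which non-normal cubic steps are also allowed.

\smallskip
\begin{tabular}{ll}
$\Delta_K$ & discriminant of $K$.\cr
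$r_1,r_2$ & numbers of real and complex places of $K$.\cr
$\sgn\chi$ & the signature $v\mapsto\chi_v(-1)$.\cr
$+,\ -$ & the two constant signatures.\cr
$e_v$ & the signature that is $-1$ at $v$ only.\cr
$\rho^\pm$ & eigenspaces of complex conjugation on $\rho$.\cr
$\epsilon(\rho)$ & global $\epsilon$-factor of $\rho$ at $s=0$, as in \cite{BD}.\cr
$\epsilon(\chi)$ & the same as $\epsilon(\Ind\chi)$.\cr
\end{tabular}
\smallskip

\noindent
The number $\epsilon(\chi)$ is the Gauss sum of $\chi$ times a constant that
depends only on $K$ and $\sgn\chi$. Its complex conjugate is
$\epsilon(\bar\chi)$.

\subsection{Modular forms and their $L$-functions}
By a {\em newform} $g$ we mean a classical newform of even weight $k$ and
trivial character, without complex multiplication. Its field of coefficients
is $\Q(g)$. We say that $g$ has {\em large weight} if $k\ge6$. The newform of
$E$ is denoted by $f$, and $\Omega_\pm=\Omega_\pm(E)$ are the real and
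imaginary N\'eron periods.

We normalise $L(g,\rho,s)$ to have centre $k/2$. The inverse roots of an Euler
polynomial at $v$ have absolute value $Nv^{(k-1)/2}$ or $Nv^{(k-2)/2}$. So
these polynomials do not vanish at $s=1$ when $k\ne4$. In large weight, the
functional equation relates $s=1$ to a point of absolute convergence, and all
the $L$-values at $s=1$ considered below are non-zero.

A {\em base change} of $g$ to $K$ is a cuspidal representation of
$\PGL_2(\A_K)$ whose local parameters are the restrictions of those of $g$.
If this is required only at the infinite places and at almost all finite
ones, we speak of a {\em weak base change}. Every newform has a base change to
every admissible field. This follows from the theorems of Dieulefait for
totally real fields (\cite{Die}, Theorem 1.2), Langlands for cyclic extensions
\cite{Lan}, and Jacquet, Piatetski-Shapiro and Shalika for cubic ones
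\cite{JPSS}. We write $L(g/K,\chi,s)$ for the $L$-function of the (weak) base
change twisted by $\chi$. For admissible $K$ it equals $L(g,\Ind\chi,s)$.

\subsection{Results on special values}
We shall use two algebraicity theorems.

\begin{theorem}\label{thmHida}
{\bf (Hida \cite{HidC}; see also \cite{Rag}, Theorem 1.1)}
Suppose that $g$ has a weak base change to a number field $K$. For each
signature $e$ of $K$ there is a period $u_g(K,e)\in\C^*$ such that, for every
character $\chi$ of signature $e$,
$$
 A(g,\chi)=\frac{L(g/K,\chi,1)}{\epsilon(\chi)\,u_g(K,e)}
$$
is algebraic, and $A(g,\chi)^\sigma=A(g,\chi^\sigma)$ for all
$\sigma\in\Gal(\Qb/\Q(g))$.
\end{theorem}

The individual Euler polynomials have the same equivariance property
(\cite{Clo}, Lemme 4.6). We fix a period for each isomorphism class of pairs
$(K,e)$. By \cite{ShiP}, we may take $u_f(\Q,+)=\Omega_+$ and
$u_f(\Q,-)=|\Omega_-|$.

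\begin{theorem}\label{thmSym}
{\bf (Shimura \cite{ShiS}, Im \cite{Im})}
Let $F$ be totally real of degree $d$.
\begin{enumerate}
\item $L(\Sym^2E/F,2)\in\pi^d\,u_f(F,+)\,u_f(F,-)\,\Q^*$.
\item If $\eta$ is a character of $F$ of signature $+$ and $\eta^2\ne1$, then
$$
 B(F,\eta)=\frac{L(\Sym^2E/F,\eta,2)}{\epsilon(\eta)^2L(\Sym^2E/F,2)}
$$
lies in $\Qb^*$, and $B(F,\eta)^\sigma=B(F,\eta^\sigma)$ for all
$\sigma\in\Gal(\Qb/\Q)$.
\end{enumerate}
\end{theorem}

Part (1) combines Theorem 4.3 and Proposition 4.13 of \cite{ShiS} with the
Klingen--Siegel theorem for $\zeta_F(2)$; both sides are expressed through the
Petersson norm. Part (2) is Im's theorem, with the Petersson norm eliminated
in the same way. The values are non-zero because $s=2$ is the edge of the
critical strip.


\section{Periods in a cyclic extension}

The aim of this section is to determine how the periods $u_f(K,e)$ change in
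one step of a tower (Theorem \ref{thmStep}). We first prove a multiple of each
period relation, and then remove the multiple by comparison with large weight.
Two auxiliary results, Propositions \ref{propFamily} and \ref{propDescent},
are proved at the end of the paper, independently of this section.

Let $\cS$ be the free abelian group on the isomorphism classes $[K,e]$, with
$K$ admissible and $e$ a signature of $K$. We write $[K]$ when $K$ is totally
imaginary. The periods define a homomorphism $u_g:\cS\to\C^*$, and we write
$x\sim_gy$ if $u_g(x-y)\in\Q(g)$.

A {\em relation} is an element of the form
\begin{equation}\label{eqRel}
 x=\sum_in_i[K_i,\sgn\chi_i],\qquad\text{where }\ \sum_in_i\Ind\chi_i=0 .
\end{equation}
The relations that can be written in this way with all
$L(E/K_i,\chi_i,1)\ne0$ form a subgroup $\cN$ of $\cS$.

\begin{lemma}\label{lemRel}
If $x$ is a relation and $g$ has large weight, then $x\sim_g0$. If $x\in\cN$,
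then $x\sim_f0$.
\end{lemma}

\begin{proof}
In both cases the $L$-values are non-zero, so \eqref{eqRel} gives
\begin{equation}\label{eqProd}
 u_g(x)^{-1}=\prod_iA(g,\chi_i)^{n_i}.
\end{equation}
The characters $\chi_i^\sigma$ represent the same element $x$. Hence the
product is fixed by every $\sigma$ that fixes $\Q(g)$.
\end{proof}

For a cyclic extension $K'/K$ of prime degree $\ell$, cut out by a character
$\eta$, and for a real place $v$ of $K$, put
$$
 z(K'/K,e)=[K',e]-\sum_{i=0}^{\ell-1}[K,e\cdot\sgn\eta^i],\qquad
 \gamma(K,v)=[K,e_v]-[K,+].
$$
Then $z(K'/K,e)$ is a relation, because
$\Ind_{K'}^K(\chi|_{K'})=\bigoplus_i\chi\eta^i$.

\begin{lemma}\label{lemAdd}
The element $[K,e]-[K,+]-\sum_{e(v)=-1}\gamma(K,v)$ is an integral combination
of elements $z(K'/K,e')$ with $K'/K$ quadratic.
\end{lemma}

\begin{proof}
Let $v\ne v'$ be real places, and choose $K'/K$ quadratic with
$\sgn\eta=e_ve_{v'}$. For any $e'$, the signatures $e'$ and $e'e_v$ agree on
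$K'$. Therefore
$$
 z(K'/K,e'e_v)-z(K'/K,e')=[K,e']+[K,e'e_ve_{v'}]-[K,e'e_v]-[K,e'e_{v'}].
$$
Now use induction on the number of places where $e$ is $-1$.
\end{proof}

Our source of non-vanishing is the following theorem.

\begin{theorem}\label{thmFH}
{\bf (Friedberg--Hoffstein \cite{FH})}
Let $\Pi$ be a unitary cuspidal representation of $\GL_2(\A_K)$ that is not
self-contragredient. Then there is a quadratic character $\lambda$, of any
prescribed signature, with $L(\Pi\otimes\lambda,1/2)\ne0$.
\end{theorem}

As $E$ has no complex multiplication, this applies to the twist of $E/K$ by
any character $\chi_0$ with $\chi_0^2\ne1$. In particular, each signature is
that of some $\chi$ with $A(f,\chi)\ne0$. Taking $\sigma$ to be complex
conjugation in Theorem \ref{thmHida}, we see that $u_f$ takes real values.

\begin{proposition}\label{propTorsion}
Let $K$ be admissible, and let $K'/K$ be cyclic of prime degree $\ell$, cut
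out by $\eta$. If $\sgn\eta=+$, then $\ell\,z(K'/K,e)\in\cN$. Otherwise
$\ell=2$, and $4\,z(K'/K,e)\in\cN$.
\end{proposition}

\begin{proof}
Suppose first that $\eta=\theta^\ell$ for some character $\theta$, necessarily
of order $\ell^2$. Theorem \ref{thmFH} gives a quadratic $\lambda$ such that
$\chi=\theta\lambda$ has signature $e$ and $L(E/K,\chi,1)\ne0$. The characters
$\chi\eta^i=\theta^{1+i\ell}\lambda$ are Galois conjugates of $\chi$. So their
$L$-values are all non-zero by Theorem \ref{thmHida}, and $z(K'/K,e)\in\cN$.

Next, suppose only that $\sgn\eta=+$. The obstruction to $\eta$ being an
$\ell$-th power lies in $H^2(K,\Z/\ell)$. As $\ell$ is prime, it vanishes if
it does so locally. It vanishes at the infinite places and at the unramified
ones, and at any finite place it is killed by an extension of degree $\ell$.
We may assume that $\eta$ is ramified somewhere. By the Grunwald--Wang
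theorem, whose special case does not arise since $8\nmid\ell^2$, there is a
character $\theta$ of order $\ell^2$ that is unramified of order $\ell^2$ at
each place where $\eta$ ramifies. Let $K_1$ be the field cut out by
$\theta^\ell$. Then $K_1\ne K'$, and $\eta|_{K_1}$ is an $\ell$-th power. The
first case applies to $K_1/K$, to $K'K_1/K'$ and to $K'K_1/K_1$. Modulo $\cN$
we obtain
$$
 \ell[K',e]\equiv[K'K_1,e]\equiv\ell[K_1,e]\equiv\ell^2[K,e].
$$

Finally, suppose that $\sgn\eta\ne+$. Take a character $\chi_0$ of order $3$.
Choose quadratic characters $\lambda_1,\lambda_2$, of signatures $e$ and
$e\cdot\sgn\eta$, with $L(E/K,\chi_0\lambda_i,1)\ne0$. If $K_1$ is cut out by
$\lambda_1\lambda_2$, then $z(K_1/K,e)\in\cN$. We may assume $K_1\ne K'$. The
same real places split in $K_1$ and in $K'$, so the second case applies to
$K'K_1/K'$ and $K'K_1/K_1$. Hence
$4[K',e]\equiv2[K'K_1,e]\equiv4[K_1,e]$, and the result follows.
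\end{proof}

\begin{proposition}\label{propTransfer}
Let $x\in\cS$. Suppose that $nx\in\cN$ for some $n\ge1$ not divisible by $8$,
and that $x\sim_g0$ for all $g$ of large weight. Then $x\sim_f0$.
\end{proposition}

\begin{proof}
Put $c=u_f(x)$. It is real, and $c^n\in\Q$ by Lemma \ref{lemRel}. Write $nx$
in the form \eqref{eqRel} with non-zero $L$-values. Apply Proposition
\ref{propFamily} to the pairs $(K_i,\chi_i)$ and a large ordinary prime $p$.
Raise the limits there to the powers $n_i$ and multiply. The factors $P$
cancel, because $\sum n_i\Ind\chi_i=0$. By \eqref{eqProd}, we get
$$
 \bigl(u_{g_j}(x)/c_j(x)\bigr)^n\longrightarrow c^n\qquad\text{in }\Qb_p .
$$
Here $c_j(x)\in\Q_p^*$, and $u_{g_j}(x)\in\Q(g_j)\subset\Q_p$ by hypothesis.
So $c^n$ is an $n$-th power in $\Q_p$.

The ordinary primes have density one \cite{Ser}. Let $n'$ be the odd part of
$n$. If $p\equiv1\bmod4$ and $c^n=y^n$ with $y\in\Q_p$, then $(c/y)^{n'}$ is a
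fourth root of unity. Hence $X^{n/n'}-c^n$ splits over $\Q_p$. By Chebotarev's
theorem $c^{n'}\in\Q(i)$, so $c^{n'}\in\Q$. Likewise, the primes
$p\equiv1\bmod n$ show that $c\in\Q(\mu_n)$. Thus all conjugates of $c$ are
real. They have the same $n'$-th power, so they are equal.
\end{proof}

\begin{theorem}\label{thmStep}
Let $K$ be admissible.
\begin{enumerate}
\item If $K'/K$ is cyclic of prime degree, then $z(K'/K,e)\sim_f0$ for all $e$.
\item If $K$ is totally imaginary and $K'/K$ is cubic, then $[K']\sim_f3[K]$.
\item Suppose that $K$ is a cyclic tower over a totally real field. If $K'/K$
is cyclic of prime degree $\ell$, and $w$ is a real place of $K'$ above $v$,
then $\gamma(K',w)\sim_f\gamma(K,v)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemma \ref{lemRel} and Propositions \ref{propTorsion}
and \ref{propTransfer}.

In (2) we may assume that $K'/K$ is not normal. Let $M/K$ be its quadratic
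resolvent and put $x=[K']-3[K]$. We have
$$
 2x=-z(K'M/K')+z(K'M/M)+3z(M/K),
$$
so $12x\in\cN$ by Proposition \ref{propTorsion}. Also
$\Ind_{K'}^K1=1\oplus\Ind_M^K\xi$ for a cubic character $\xi$. So
$[K']-[K]-[M]$ is a relation, and hence so is $x$. Proposition
\ref{propTransfer} applies.

Consider (3) with $\ell=2$, and let $\eta$ cut out $K'$. Take a character
$\chi_0$ of $K$ of order $3$. Choose a quadratic character $\lambda$ of $K'$,
of signature $e_w$, with $L(E/K',\chi_0\lambda,1)\ne0$. It differs from its
conjugate over $K$, so $\tau=\Ind_{K'}^K\lambda$ has dihedral image of order
$8$. Thus $\tau$ is also induced from a character $\mu$ of the field $K_1$ cut
out by $\det\tau$. Complex conjugation acts on $\tau$ with determinant $-1$ at
$v$ and at the real places that become complex in $K'$. It acts trivially at
the other real places. So $\sgn\det\tau=e_v\cdot\sgn\eta$ and $\sgn\mu=+$.
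The two descriptions of $\tau\otimes\chi_0$ show that
$[K',e_w]-[K_1,+]\in\cN$. By (1) and Lemma \ref{lemAdd},
$$
 \gamma(K',w)\sim_f[K_1,+]-[K',+]
 \sim_f[K,e_v\cdot\sgn\eta]-[K,\sgn\eta]\sim_f\gamma(K,v).
$$

Now let $\ell$ be odd, and put $x=\gamma(K',w)-\gamma(K,v)$. Let $W$ be the set
of the $\ell$ places of $K'$ above $v$. They are conjugate, so $\gamma(K',w)$
is the same element of $\cS$ for all $w\in W$. By Lemma \ref{lemAdd},
$\ell x$ differs from $z(K'/K,e_v)-z(K'/K,+)$ by a combination of elements $z$
of quadratic extensions. Hence $4\ell^2x\in\cN$ by Proposition
\ref{propTorsion}. It remains to show that $x\sim_g0$ when $g$ has large
weight.

Choose a quadratic character of $K'$ of signature $e_w$. For $I\subset W$, let
$\lambda_I$ be the product of its conjugates that is odd exactly at the places
in $I$. Let $L/K'$ be cut out by all the $\lambda_I$ with $|I|$ even. Then
$\Gal(L/K)\cong(\Z/2)^{\ell-1}\rtimes\Z/\ell$. Let $M$ be the fixed field of
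$\Z/\ell$. This group acts freely on the non-empty even subsets of $W$, so
\begin{equation}\label{eqM}
 \Ind_M^K1=1\oplus\bigoplus_I\Ind_{K'}^K\lambda_I ,
\end{equation}
where $I$ runs over representatives of the orbits.

Let $\nu$ be a quadratic character of $K$ of signature $e_v$. Complex
conjugation at $v$ is a non-trivial element of $(\Z/2)^{\ell-1}$. So $M$ has
no real place above $v$, and $\nu|_M$ has signature $+$. By Proposition
\ref{propDescent}, $g$ has a weak base change to $M$. Theorem \ref{thmHida}
over $M$ now gives
$$
 \frac{L(g,\Ind(\nu|_M),1)/\epsilon(\nu|_M)}{L(g,\Ind1_M,1)/\epsilon(1_M)}
 \in\Q(g)^* ,
$$
since the finitely many Euler factors that may differ take values in $\Q(g)^*$.

We evaluate the same quotient using \eqref{eqM} and Theorem \ref{thmHida} over
$K$ and $K'$. The character $\lambda_I\nu$ is odd exactly on $W\setminus I$.
By Lemmas \ref{lemRel} and \ref{lemAdd}, we get
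$$
 \gamma(K,v)+\sum_I(\ell-2|I|)\,\gamma(K',w)\sim_g0 .
$$
The sum of $\ell-2|I|$ over all even subsets of $W$ is $0$. Its sum over the
orbits of non-empty ones is therefore $-1$. Thus $x\sim_g0$, and Proposition
\ref{propTransfer} completes the proof.
\end{proof}


\section{Solvable towers}

For $\chi$ of signature $e$, the dimensions $d^\pm=\dim(\Ind\chi)^\pm$ depend
only on $[K,e]$. Define a homomorphism $c:\cS\to\R^*/\Q^*$ by
$$
 c[K,e]=\frac{u_f(K,e)}{\Omega_+^{d^+}|\Omega_-|^{d^-}} .
$$
The number $R(E,\Ind\chi)$ is $A(f,\chi)$ times this quotient. So we want to
show that $c[K,e]=1$. We know that $c[\Q,\pm]=1$. The equivalences in Theorem
\ref{thmStep} preserve $d^+$ and $d^-$, and hence give equalities between
values of $c$.

Put $\delta(K)=c[K,+]\,c[K,-]$. By Lemma \ref{lemAdd} and Theorem
\ref{thmStep}(1), we have $\delta(K)=c[K,e]\,c[K,-e]$ for every $e$, and then
\begin{equation}\label{eqDelta}
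 \delta(K')=\delta(K)^{[K':K]}
\end{equation}
for $K'/K$ cyclic of prime degree. The same formula holds for $K'/K$ cubic.
For totally imaginary $K$ this follows from Theorem \ref{thmStep}(2).
Otherwise we apply that statement to $K'(i)/K(i)$, noting that
$\delta(K)=c[K(i)]$ and $\delta(K')=c[K'(i)]$.

\begin{proposition}\label{propReal}
For every totally real field $F$ we have $\delta(F)=1$.
\end{proposition}

\begin{proof}
By Theorem \ref{thmSym}(1) and \eqref{eqDelta}, the quotient $B$ of Theorem
\ref{thmSym}(2) is rational for quadratic characters of signature $+$, over
any totally real field. So its equivariance holds for all characters of
signature $+$.

Let $d=[F:\Q]$. By the form of Brauer's theorem for virtual representations of
dimension zero (\cite{DelC}, Proposition 1.5),
$$
 \Ind1_F-d\cdot1=\sum_in_i(\Ind\eta_i-\Ind1_{F_i}),
$$
where the $\eta_i$ are characters of $\Gal(\tilde F/F_i)$ and $\tilde F$ is the
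Galois closure of $F$. Since $\epsilon(1_{F_i})^2$ and $\epsilon(1_F)^2$ are
rational,
$$
 \frac{L(\Sym^2E/F,2)}{L(\Sym^2E/\Q,2)^d}\in\Q^*\prod_iB(F_i,\eta_i)^{n_i}.
$$
Replacing the $\eta_i$ by $\eta_i^\sigma$ changes neither the left-hand side
nor the rational factor. So the product is rational, and Theorem
\ref{thmSym}(1) gives $\delta(F)=\delta(\Q)^d=1$.
\end{proof}

\begin{theorem}\label{thmMAIN}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication. Let $F$
be a totally real field, with Galois closure $\tilde F$. Let $K/F$ be a finite
extension satisfying one of the following conditions.
\begin{enumerate}
\item $K$ is totally imaginary, and is obtained from $F$ by successive cyclic
or cubic extensions.
\item $K$ is a cyclic tower over $F$, the group $\Gal(\tilde F/\Q)$ is
solvable, and either $[\tilde F:F]$ is odd (for instance $F=\Q$) or $[K:F]$ is
even.
\end{enumerate}
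Let $\chi$ be any character of finite order of $K$, and let $\rho=\Ind\chi$.
Then $R(E,\rho)\in\Qb$, and
$$
 R(E,\rho)^\sigma=R(E,\rho^\sigma)\qquad
 \text{for all }\sigma\in\Gal(\Qb/\Q).
$$
Without the parity condition in {\rm(2)}, $R(E,\rho)$ is still algebraic, and
the formula holds up to sign.
\end{theorem}

\begin{proof}
(1) By Proposition \ref{propReal} and \eqref{eqDelta}, $\delta$ is trivial on
every field in the chain from $F$ to $K$. Let $K_j$ be the first totally
imaginary one. Then $K_j/K_{j-1}$ is quadratic, with character of signature
$-$. So $c[K_j]=\delta(K_{j-1})=1$. Parts (1) and (2) of Theorem \ref{thmStep}
give $c[K]=c[K_j]^{[K:K_j]}=1$.

(2) The extensions $\tilde F/\Q$, $\tilde F/F$ and $K/F$ are cyclic towers. We
have $c(\gamma(\Q,\infty))=1$. Apply Theorem \ref{thmStep}(3) up the first
tower, down the second and up the third. As $\tilde F$ is totally real, this
shows that $c(\gamma(M,v))=1$ for every real place $v$ of every field $M$ in
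these towers.

By Lemma \ref{lemAdd}, $c[M,e]$ is then independent of $e$. Call it $c(M)$.
Theorem \ref{thmStep}(1) gives
$$
 c(F)^{[\tilde F:F]}=c(\tilde F)=c(\Q)^{[\tilde F:\Q]}=1,\qquad
 c(K)=c(F)^{[K:F]} .
$$
Moreover $c(F)^2=\delta(F)=1$. So $c(K)^2=1$ in all cases, and $c(K)=1$ under
the parity condition.
\end{proof}

\begin{corollary}\label{corGroups}
Statement {\rm(D)} holds for every Artin representation over $\Q$ whose image
has an abelian normal subgroup with nilpotent quotient. It also holds for
every monomial Artin representation whose image has odd order.
\end{corollary}

\begin{proof}
Since $R(E,\rho)$ is multiplicative in $\rho$, we may assume in the first case
that $\rho$ is irreducible. It is then induced from a character of a subgroup
that contains the abelian normal subgroup (\cite{Isa}, Theorem 6.22). Such a
subgroup is subnormal, so its fixed field is a cyclic tower over $\Q$. In the
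second case the field cut out by $\rho$ is totally real, and it is solvable by
the Feit--Thompson theorem. We apply (2) with $F=K$.
\end{proof}

\begin{corollary}\label{corBSD}
If $K$ satisfies {\rm(1)} or {\rm(2)} of Theorem \ref{thmMAIN}, then
$$
 \frac{L(E/K,1)\sqrt{|\Delta_K|}}
 {\Omega_+(E)^{r_1+r_2}|\Omega_-(E)|^{r_2}}\in\Q .
$$
\end{corollary}

\begin{proof}
For $\chi=1$ we have $\epsilon(\chi)=\sqrt{|\Delta_K|}$, so the quotient is
$|\Delta_K|\,R(E,\Ind\chi)$.
\end{proof}

\begin{remark}\label{rmLimits}
The method does not give (D) for all $\rho$, even if base change is granted.
Following a real place through a non-normal extension such as
$\Q(\sqrt[p]{m})/\Q$ would require non-vanishing results for $L$-functions of
higher degree. So would reaching a general non-solvable field. For
non-monomial $\rho$, Brauer induction may express $L(E,\rho,1)$ as $0/0$.
\end{remark}

\subsection*{Variation with the weight}

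We now prove the approximation statement used in Proposition
\ref{propTransfer}. Let $(K_i,\chi_i)$ be finitely many pairs with $K_i$
admissible and $L(E/K_i,\chi_i,1)\ne0$. Let $\Sigma$ be the set of rational
primes at which $E$ has bad reduction or some $\Ind\chi_i$ is ramified.

Suppose that $p\notin\Sigma$, and that $g$ is $p$-ordinary, of level prime to
$p$ and weight $k\ne4$. Let $\beta_g$ be the non-unit root of its Hecke
polynomial at $p$. For $\rho$ unramified outside $\Sigma$, put
$$
 P(g,\rho)=\det(1-\beta_gp^{-1}\Phi_p\,|\,\rho)
 \prod_{q\in\Sigma}L_q(g,\rho,1)^{-1}.
$$
This is non-zero, multiplicative in $\rho$, and Galois-equivariant over
$\Q(g,\beta_g)$.

\begin{proposition}\label{propFamily}
For every sufficiently large ordinary prime $p$ of $E$, there are $p$-ordinary
newforms $g_1,g_2,\dots$ of large weight and of the same level as $f$, with
$\Q(g_j)\subset\Q_p$, and homomorphisms $c_j:\cS\to\Q_p^*$, such that
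$$
 c_j([K_i,\sgn\chi_i])\,P(g_j,\Ind\chi_i)\,A(g_j,\chi_i)
 \longrightarrow P(f,\Ind\chi_i)\,A(f,\chi_i)
$$
in $\Qb_p$, for every $i$.
\end{proposition}

\begin{proof}
The Hida family through $f$ is \'etale over weight space at $f$ (\cite{HidG};
see \cite{GS}, \S2). Its Hecke eigenvalues are therefore analytic functions,
defined over $\Q_p$, on a disc around weight $2$. Take $k_j=2+(p-1)p^j$ with
$j$ large. The member of weight $k_j$ is the ordinary stabilisation of a
newform $g_j$ of the same level as $f$, with trivial character and
$\Q(g_j,\beta_{g_j})\subset\Q_p$. For large $j$ it has no complex
multiplication, as only finitely many quadratic fields are possible and
$g_j\to f$.

At a bad prime of $E$, the inertial type of $g_j$ is that of $f$ for large $j$.
The same is true of the rank of the monodromy operator. Indeed, having
non-zero monodromy is an open condition, and it is closed here because it
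forces the Frobenius eigenvalues to have ratio $q^{\pm1}$. Hence the base
changes of $f$ and $g_j$ to $K_i$ have the same conductor.

It suffices to treat together the $\chi_i$ that belong to one class $[K,e]$.
Let $\fn$ be the common conductor over $K$, and put $r=r_1+r_2$. Let $Y$ be the
locally symmetric space of $\GL_2/K$ of level $U_1(\fn)\cap U_0(p)$, taken
modulo the centre at infinity. For large $p$, its isotropy groups have order
prime to $p$.

Put $\Lambda=\Z_p[[1+p\Z_p]]$, and let $\langle\,\rangle:\Z_p^*\to\Lambda^*$ be
the projection to $1+p\Z_p$. Let $\cD$ be the module of $\Lambda$-valued
measures on $\cO_K\otimes\Z_p$. It defines a local system on $Y$ through the
action
$$
 \int\phi\;d\bigl(\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mu\bigr)
 =\int\langle N_{K/\Q}(cz+d)\rangle\,\phi\Bigl(\frac{az+b}{cz+d}\Bigr)d\mu(z).
$$
We use Hida's control theorem (\cite{HidO}; compare \cite{GS,BW}). The ordinary
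part of $H^i_c(Y,\cD)$ is finitely generated over $\Lambda$. After inverting
$p$, the ordinary cohomology of the weight $k$ specialisation of $\cD$ is the
classical ordinary cohomology of parallel weight $k$.

Extend scalars to the analytic functions on a small closed disc around weight
$2$. Take the eigenspace for the archimedean component group that pairs with
characters of signature $e$. The Hecke algebra is finite over the disc. So,
after shrinking the disc, there is a direct summand $H^*$ that accounts in
weight $2$ for exactly the eigensystem of $f/K$. It accounts for the
eigensystem of $g_j/K$ when $j$ is large. Write $H^*_k$ for the corresponding
summand in weight $k$, and $I_k$ for the ideal of that weight. There are exact
sequences
$$
 0\to H^r/I_kH^r\to H^r_k\to H^{r+1}[I_k]\to0 .
$$
By the Eichler--Shimura--Harder isomorphism \cite{Har} and the theory of
newforms, $\dim H^r_2=1$ and $H^r_{k_j}\ne0$. Since $H^{r+1}[I_{k_j}]=0$ for
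large $j$, the module $H^r$ has positive rank. Since $\dim H^r/I_2H^r\le1$, it
is free of rank one on a smaller disc. A generator $\omega$ specialises to a
basis of $H^r_k$, for $k=2$ and for $k=k_j$. That basis vector is a multiple of
the class of the ordinary stabilisation of the newform of $f/K$ or $g_j/K$.

For $x\in\prod_{q\in\Sigma}K\otimes\Q_q$, the map
$y\mapsto\left(\begin{smallmatrix}y&yx\\0&1\end{smallmatrix}\right)$ on the
id\`ele class group defines a locally finite $r$-cycle in $Y$, at a
sufficiently small level prime to $p$. Pull $\omega$ back to it, take the total
mass of the measure, and integrate against $\chi_i$. The result is an analytic
function of the weight. In weight $k$ it is the usual modular symbol for the
point $s=1$. That is, it equals the finite part of the Hecke zeta integral of
the translated form, times a non-zero constant independent of $x$ and $i$
(\cite{HidC}; see also \cite{BW}).

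Translation by $x$ multiplies the Kirillov function at $\Sigma$ by
$y\mapsto\psi(xy)$, where $\psi$ is the standard additive character. The
Kirillov function of a new vector is supported on the inverse different, and
is a non-zero constant on its generators. A finite linear combination of
translations therefore turns it into that constant times $\chi_i^{-1}$ on the
generators, and zero elsewhere. This combination does not depend on the
weight. It removes the Euler factors at $\Sigma$, while the stabilisation at
$p$ contributes the first factor of $P$. We obtain analytic functions
$\mathcal L_i(k)$ such that, for $g=f$ or $g=g_j$ of weight $k$,
$$
 \mathcal L_i(k)=C_k\,a(g,\chi_i),\qquad
 a(g,\chi)=P(g,\Ind\chi)A(g,\chi),
$$
with $C_k\in\Qb_p^*$ independent of $i$. So the required limits hold with the
constants $C_{k_j}/C_2$.

It remains to replace these by elements of $\Q_p^*$. Let $\chi$ be one of the
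$\chi_i$. By equivariance, $a(f,\chi)$ and $a(g_j,\chi)$ lie in $\Q_p(\chi)$.
Choose $b$ in this field with $\Tr(b\,a(f,\chi))=1$, the trace being taken to
$\Q_p$. Our construction also applies to the conjugates of $\chi$, so
$$
 (C_{k_j}/C_2)\Tr(b\,a(g_j,\chi))\to1 .
$$
We may thus take $c_j([K,e])=\Tr(b\,a(g_j,\chi))^{-1}$.
\end{proof}

\subsection*{Descent in odd degree}

Finally, we construct the base change used in Theorem \ref{thmStep}(3). Cyclic
descent provides a candidate whose Satake parameters are correct up to roots of
unity. We show that these roots of unity are trivial by deforming $g$ in a
family in which the two Frobenius eigenvalues are conjugate.

\begin{proposition}\label{propDescent}
Let $F_0\subset M_0\subset L_0$ be number fields. Suppose that $F_0$ is totally
real, that $L_0$ is a cyclic tower over $F_0$, and that $L_0/M_0$ is cyclic of
odd prime degree $\ell$. Then every newform $g$ has a weak base change to $M_0$.
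\end{proposition}

\begin{proof}
Let $g$ have weight $k$ and level $N$. We normalise Galois representations so
that Frobenius at $w$ has determinant $Nw$. Its trace is then the eigenvalue of
the Hecke operator $T_w$ of $\PGL_2$.

The base change of $g$ to $L_0$ descends to $M_0$ by \cite{Lan}. As $\ell$ is
odd, exactly one descent $\Pi$ has trivial central character. Let $v_0$ be a
place of $M_0$ above a prime $q\nmid N\Delta_{L_0}$, and let $\alpha_0,\beta_0$
be the Frobenius eigenvalues of $g$ at $v_0$. The parameters of $\Pi_{v_0}$ are
$\zeta_0\alpha_0$ and $\zeta_0^{-1}\beta_0$ for some $\zeta_0\in\mu_\ell$. We
must show that $\zeta_0=1$ for almost all $v_0$.

\smallskip\noindent{\em Step 1: choice of a prime and a field.}
Let $\xi$ be the ratio of the Frobenius eigenvalues of $g$ at $q$. The
classical coefficient $a_q$ satisfies $a_q^2=q^{k-1}(2+\xi+\xi^{-1})$. Only
finitely many roots of unity can occur as $\xi$, and $k-1$ is odd. Comparing
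valuations at $q$, we see that for almost all $q$ either $\xi=-1$ or $\xi$ has
infinite order. We assume this.

There are infinitely many primes $\fp$ modulo which $\xi$ has order a power of
$2$. This is clear for $\xi=-1$. Otherwise it follows from the finiteness of
the set of solutions of the unit equation, applied to $\xi^{2^a}$ and
$1-\xi^{2^a}$. Let $\tilde L$ be the Galois closure of $L_0/F_0$. Choose such a
$\fp$, of residue characteristic $p>k+5$ prime to
$qN\Delta_{L_0}[\tilde L:\Q]$. By \cite{Rib}, for $p$ large the image of the
residual representation $\bar\rho$ of $g$ contains $\SL_2(\mathbb F_p)$, also
over $F_0$ and its solvable extensions. Let $\cO$ be a sufficiently large
$p$-adic coefficient ring, with uniformiser $\varpi$.

By \cite{CHT}, Lemma 4.1.2, there is a totally real solvable Galois extension
$F/F_0$ of even degree, linearly disjoint from $\tilde L$, with the following
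local behaviour.
\begin{itemize}
\item The places above $p$ split.
\item The places above $q$ are unramified of residue degree $2^ap$, and
$\bar\rho$ is scalar on the Frobenius elements of $F$ above $q$.
\item Above the primes dividing $N\Delta_{L_0}$, the completions of $F$ contain
those of $\tilde L$. At these places the norm is $1$ modulo $p$, $\bar\rho$ is
trivial, and $g/F$ has an Iwahori-fixed vector.
\end{itemize}
Put $M=M_0F$ and $L=L_0F$. Fix a place $v$ of $M$ above $v_0$. Let $\fq$ be the
place of $F$ below it, and $m$ the residue degree of $v$ over $\fq$.

Let $h$ be a Hilbert eigenform over $F$ of parallel weight $k$ and trivial
central character that lifts $\bar\rho$. Base change to $L$ followed by descent
gives a cuspidal representation $\Pi(h)$ of $\PGL_2(\A_M)$. It is the local
base change of $h$ at every place that splits in $L$. These include the
infinite places and those dividing $N\Delta_{L_0}$. If $h$ is unramified at
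$\fq$, with Frobenius eigenvalues $\alpha_h,\beta_h$, then $T_v$ acts on
$\Pi(h)$ by
\begin{equation}\label{eqZeta}
 \zeta\alpha_h^m+\zeta^{-1}\beta_h^m\qquad\text{for some }\zeta\in\mu_\ell .
\end{equation}
Now $\Pi(g)$ is the base change of $\Pi$, and $v$ has degree prime to $\ell$
over $v_0$. By our assumption on $\xi$, it is enough to prove that
\eqref{eqZeta} holds for $h=g$ with $\zeta=1$.

\smallskip\noindent{\em Step 2: choice of a Hecke operator.}
Let $Y$ be the locally symmetric space of $\PGL_2/M$, with Iwahori level at
the places where $\Pi(g)$ is ramified and standard maximal compact level at all
other places, including the infinite ones. Its isotropy groups have order prime
to $p$, since $p$ is unramified in $M$. Let $V$ be the local system of
$\cO$-modules of parallel weight $k$, and let $r$ be the number of infinite
places of $M$. By \cite{Har}, the $\Pi(g)$-part of $H^i(Y,V)[1/p]$ is zero for
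$i<r$ and one-dimensional for $i=r$.

No other eigensystem in $H^*(Y,V)[1/p]$ agrees with $\Pi(g)$ at almost all
places that split in $L$. Indeed, a cuspidal one would have the same base
change to $L$ by \cite{Ram}, and so would be $\Pi(g)$. A non-cuspidal one would
make the Galois representation of $g$ reducible over $L$.

We can therefore choose an integral combination $T'$ of operators $T_w$, at
good places $w\nmid pq$ that split in $L$, with the following property. Let
$t_0$ be its eigenvalue on $\Pi(g)$, and put $T=T'+T_v$. Then
\begin{equation}\label{eqSep}
\begin{array}{c}
 \text{no eigensystem in $H^*(Y,V)[1/p]$ other than that of $\Pi(g)$}\\
 \text{sends $T$ to one of the numbers }
 t_0+\zeta\alpha_g^m+\zeta^{-1}\beta_g^m,\quad\zeta\in\mu_\ell .
\end{array}
\end{equation}

\smallskip\noindent{\em Step 3: patching over $F$.}
We use the Taylor--Wiles--Kisin construction for the totally definite
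quaternion algebra over $F$ that is split at all finite places (\cite{Kis},
\S3; \cite{Gee}, \S5). We fix the determinant. The local conditions are
Fontaine--Laffaille above $p$ and unipotent ramification at the ramified places
of $g/F$. We also take a framing at $\fq$, where the lifts are unramified.

The construction gives sets $Q_n$ of a fixed number of primes $w$ of $F$. They
satisfy $Nw\equiv1\bmod p^n$, and $\bar\rho(\Phi_w)$ has distinct eigenvalues
$\bar\alpha_w^{\pm1}$. We may take them to split in $\tilde LF$. Indeed, this
extension has degree prime to $p$ and does not destroy the large image, so the
usual Chebotarev argument can be run over it.

Let $\Delta_n$ be the maximal $p$-quotient of $\prod_{w\in Q_n}(\cO_F/w)^*$,
written as a quotient of $\Delta=\Z_p^{|Q_n|}$. Let $S_\infty$ be the power
series ring over $\cO[[\Delta]]$ in the framing variables. The construction
also gives the following data.
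\begin{itemize}
\item A ring $R_\infty$, which is a power series ring over the completed tensor
product of the local lifting rings. It surjects onto the framed global
deformation ring at each level $Q_n$.
\item Framed modules of modular forms $\mathcal M_n$, on which the operators
$U_w-\bar\alpha_w$ are nilpotent modulo the maximal ideal. They are free of a
fixed rank over $S_\infty\otimes_{\cO[[\Delta]]}\cO[\Delta_n]$.
\item A map $S_\infty\to R_\infty$, and an $R_\infty$-module $\mathcal M_\infty$
that is finite and free over $S_\infty$. Along a subsequence, the matrices of
the action of $R_\infty$ on $\mathcal M_n$ converge to those on
$\mathcal M_\infty$. The support of $\mathcal M_\infty$ is a union of
irreducible components of $\Spec R_\infty$, each finite and surjective over
$\Spec S_\infty$.
\end{itemize}
The form $g/F$ defines a point of the support above the augmentation ideal of
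$S_\infty$. Let $\Spec B_0$ be a component of the support through it, with
$B_0$ a domain.

The operator $T'$ corresponds to a combination of traces of Frobenius elements
in the global deformation ring at level $Q_n$. Lift it to $t_n\in R_\infty$.
Passing to a subsequence, we may assume that $t_n$ converges to an element $t$.
Its value at the point of $g$ is $t_0$.

Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the universal
lift of the scalar matrix $\bar\rho(\Phi_\fq)$. The lifting ring at $\fq$ is the
power series ring in $a-d$, $b$ and $c$. So $B_0$ is a power series ring in
these three variables over a domain of characteristic zero. The discriminant
$(a-d)^2+4bc$ is not a square in its field of fractions. Adjoining the
eigenvalues $\alpha,\beta$ of the universal lift therefore gives a
{\em domain} $B$, with an involution over $B_0$ that exchanges them. We have
$\alpha^m\ne\beta^m$, since the discriminant is not constant. Put
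$$
 t_\zeta=t+\zeta\alpha^m+\zeta^{-1}\beta^m\in B .
$$

\smallskip\noindent{\em Step 4: patching over $M$.}
Let $Y_0(Q_n)$ be obtained from $Y$ by imposing Iwahori level at all places
$w'$ of $M$ above $Q_n$. The product of these Iwahori subgroups maps onto
$\Delta_n$, by multiplying the ratios of the diagonal entries. This defines a
$\Delta_n$-covering of $Y_0(Q_n)$, whose cochains with values in $V$ form a
perfect complex over $\cO[\Delta_n]$. Let $C_n$ be the direct summand on which
every $U_{w'}-\bar\alpha_w$ is nilpotent modulo the maximal ideal, where $w$
lies below $w'$. Represent it by a minimal complex of free modules, and
represent $T$ by an endomorphism of that complex.

As in \cite{CG,KT}, the complex $C_n\otimes_{\cO[\Delta_n]}\cO$ is a direct
summand of the cochain complex of $(Y,V)$, compatibly with $T$ up to homotopy.
We recall why, as no Galois representations over $M$ are available. Modulo
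$\varpi$, the Iwahori--Hecke algebra at $w'$ is the group algebra of the
infinite dihedral group generated by $U_{w'}$ and a reflection $s_{w'}$, with
$s_{w'}U_{w'}s_{w'}=U_{w'}^{-1}$. The trace to $Y$ followed by pull-back is
$\prod_{w'}(1+s_{w'})$. Since $\bar\alpha_w\ne\bar\alpha_w^{-1}$, its
projection to our summand is the identity on cohomology modulo $\varpi$. It is
therefore a homotopy equivalence.

In particular the ranks of the $C_n$ are bounded. Passing to a subsequence, we
may assume that the matrices of the differentials, of $T$, and of the above
maps and homotopies all converge. The limit is a bounded complex $C$ of finite
free $\cO[[\Delta]]$-modules with an endomorphism $T$. The cohomology of
$C\otimes_{\cO[[\Delta]]}\cO$ is a $T$-stable direct summand of $H^*(Y,V)$.

\smallskip\noindent{\em Step 5: conclusion.}
For $x\in\Spec B$, let $C_x$ be the specialisation of $C$ to the residue field
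of $x$. Let $Z_\zeta$ be the set of $x$ such that $t_\zeta(x)$ is an eigenvalue
of $T$ on $H^i(C_x)$ for some $i\le r$. Equivalently, the mapping fibre of
$T-t_\zeta$ on $C_x$ has non-zero cohomology in some degree at most $r$. This
is a closed condition on the ranks of the differentials, so $Z_\zeta$ is
Zariski closed.

Let $y:S_\infty\to\Qb_p$ be a continuous homomorphism that has finite order on
$\Delta$, and let $x$ be a $\Qb_p$-point of $\Spec B$ above it. Then $x$ gives
a system of eigenvalues of $R_\infty$ on $\mathcal M_\infty\otimes_y\Qb_p$. It
is thus a limit of systems of eigenvalues on $\mathcal M_n\otimes_y\Qb_p$.
These belong to Hilbert eigenforms $h_n$.

The primes of $Q_n$ split in $L$, so $\Pi(h_n)$ has the same local components
there as $h_n$. Hence it contributes to $H^r(C_n\otimes_y\Qb_p)$. Along a
subsequence, the root of unity $\zeta$ in \eqref{eqZeta} is the same for all
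$h_n$, the eigenvalues being ordered so that $\alpha_{h_n}\to\alpha(x)$. The
eigenvalue of $T$ on $\Pi(h_n)$ then tends to $t_\zeta(x)$. The rank condition
is preserved under $p$-adic limits, so $x\in Z_\zeta$.

Such points $x$ are Zariski dense, because the points $y$ are dense in
$\Spec S_\infty$ and $B$ is a finite extension of $S_\infty$. As $B$ is a
domain, $Z_\zeta=\Spec B$ for some $\zeta$. Applying the involution gives
$Z_{\zeta^{-1}}=\Spec B$ as well.

Let $x_0$ be a point of $\Spec B$ above the point of $g$. Suppose that
$\zeta\ne1$. Since $\ell$ is odd, we have $t_\zeta\ne t_{\zeta^{-1}}$. Consider
the mapping fibre of $(T-t_\zeta)(T-t_{\zeta^{-1}})$. At the generic point, its
cohomology in degrees at most $r$ has total dimension at least $2$. By
semicontinuity the same holds at $x_0$. But by \eqref{eqSep} and Step 4, this
operator is invertible on $H^i(C_{x_0})$ for $i<r$, and has a kernel of
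dimension at most $1$ on $H^r(C_{x_0})$. This is a contradiction.

So $\zeta=1$ and $x_0\in Z_1$. By \eqref{eqSep}, $T_v$ acts on $\Pi(g)$ by
$\alpha_g^m+\beta_g^m$, as required.
\end{proof}


\end{document}
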